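\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ro}{\mathbf R}
\newcommand{\no}{\mathbf N}
\newcommand{\rr}[1]{\mathbf R^{#1}}
\newcommand{\dd}{\mathrm d}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\ep}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cS}{\mathscr S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\rB}{\operatorname{B}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

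\title[The quartic anharmonic Schr\"odinger equation]{Propagation of wave packets and energy-critical well-posedness for the quartic anharmonic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the oscillator $-\Delta+|x|^4$ with an arbitrary quadratic perturbation. We show that wave packets follow the Hamilton flow on a time interval that does not depend on their energy. From this we derive Strichartz estimates without loss of derivatives, and we prove that the defocusing energy-critical equation in dimension three is globally well posed for all data of finite energy.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{sec:intro}

We investigate how singularities travel, and how often they can refocus, for the Cauchy problem
\begin{equation}\label{eq:CP}
\begin{cases}
\partial_t u+iAu=0\\
u(0,x)=u_0(x)
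\end{cases},\qquad (t,x)\in\ro\times\rr d,\quad d\geqs3,
\end{equation}
where $A$ is the quartic anharmonic oscillator
\begin{equation}\label{eq:A}
A=-\Delta+V,\qquad V(x)=|x|^4+W(x).
\end{equation}
Here $W$ is any real polynomial of degree at most two. It need not be small or radial. A constant added to $W$ changes only the phase of $u$, so we assume $V\geqs1$. We write $\cH^r$ for the domain of $A^{r/2}$, with norm $\|A^{r/2}f\|_{L^2}$. This is the anisotropic Shubin--Sobolev space $M_{2,2r}$, see \cite[Proposition~3.1]{CRW2}.

For potentials of at most quadratic growth, wave packets follow the Hamilton flow \cite{Tataru}, the dispersive estimate holds for short times \cite{Fujiwara}, and there is a global theory for the energy-critical nonlinear equation in a trap \cite{KVZ,Jao1,Jao2}. Each of these results meets the same obstacle for \eqref{eq:A}. A particle of energy $N^2$ crosses the well about $N^{1/2}$ times in unit time, so every fixed $t\neq0$ is a long time at high energy. In dimension one this makes the fundamental solution nowhere $C^1$ \cite{Yajima}. We prove a counterpart of each of the three results.

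Our starting point is the work of Cappiello, Rodino and Wahlberg \cite{CRW1,CRW2} on Hamiltonians $(|x|^{2k}+|\xi|^{2m})^p$. For powers $a^p$ of
\begin{equation*}
a(x,\xi)=|x|^4+|\xi|^2
\end{equation*}
they determine the propagation of the anisotropic Gabor wave front set when $p\leqs\frac34$. For $p=1$ they show that singularities remain in the same energy shells, without locating them inside a shell. Rodino and Wahlberg \cite{RW} have since obtained a propagation theorem for filters of singularities when $d=1$ and $p\leqs\frac78$. Our first result concerns $p=1$.

For $N\geqs1$ let $h=N^{-3/2}$ and $D_Nf(x)=N^{d/4}f(N^{1/2}x)$. Then
\begin{equation}\label{eq:scaling}
D_Ne^{-itA}D_N^{-1}=e^{-isA_h/h},\qquad s=h^{-1/3}t,\qquad A_h=-h^2\Delta+|x|^4+h^{2/3}W_h,
\end{equation}
where the polynomial $W_h(x)=N^{-1}W(N^{1/2}x)$ has bounded coefficients. For $z=(y,\eta)\in\rr{2d}$ we define the wave packet and the short-time Fourier transform
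\begin{equation*}
\fy_z(x)=(\pi h)^{-d/4}e^{i\la x-y,\eta\ra/h-|x-y|^2/(2h)},\qquad \cV f(z)=(2\pi h)^{-d/2}(f,\fy_z).
\end{equation*}
The map $\cV:L^2(\rr d)\to L^2(\rr{2d})$ is an isometry. Let $\chi_s$ be the Hamilton flow of $a$.

\begin{theorem}\label{thm:prop}
Let $0<\ep\leqs\frac1{18}$ and set $\rho(s)=(1+|s|)h^{1/2-\ep}+h^{2/3}s^2$. There exists $C>0$ such that
\begin{equation}\label{eq:prop}
\big\|\cV\big(e^{-isA_h/h}\fy_z\big)\big\|_{L^2(\{w:\ |w-\chi_s(z)|\geqs C\rho(s)\})}=O(h^\infty),
\end{equation}
uniformly for $\frac1{16}\leqs a(z)\leqs16$ and $|s|\leqs h^{-1/3}$. If $W$ is radial then the term $h^{2/3}s^2$ may be omitted.
\end{theorem}

The range of $s$ corresponds to $|t|\leqs1$, and $\rho(s)\leqs2h^{1/6-\ep}+t^2$. Long time semiclassical propagation is studied in \cite{CR,BR,SVT}, where times that are powers of $1/h$ are reached for stable or integrable motion. Theorem \ref{thm:prop} does not assume that the perturbed system is integrable.

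We turn to Strichartz estimates. Those of Yajima and Zhang \cite{YZ} and Mizutani \cite{Mizutani} are, as far as we know, the best available for \eqref{eq:A}. They lose $\frac1{2p}$ derivatives in $L^p_t$ compared with the free equation, and with Sobolev embedding they give
\begin{equation}\label{eq:YZ}
\|e^{-itA}f\|_{L^p([0,1],L^\infty)}\lesssim\|f\|_{\cH^r},\qquad r>\frac d2-\frac2p+\frac1{2p}.
\end{equation}
As on compact manifolds \cite{BGT}, the loss comes from allowing the solution to concentrate once during every crossing. We remove it.

\begin{theorem}\label{thm:strichartz}
If $\frac72<p<\infty$ then
\begin{equation}\label{eq:strichartz}
\|e^{-itA}f\|_{L^p([0,1],L^\infty(\rr d))}\lesssim\|f\|_{\cH^{d/2-2/p}}.
\end{equation}
\end{theorem}

The index $\frac d2-\frac2p$ is the one dictated by scaling. Some restriction on $p$ is necessary, and the theorem is false for certain other potentials of quartic growth, see Remarks \ref{rem:p} and \ref{rem:twist}.

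For $d=3$ and $p=4$ the right hand side of \eqref{eq:strichartz} is the energy norm. This opens the way to the energy-critical problem
\begin{equation}\label{eq:NLS}
\begin{cases}
\partial_t u+iAu+i|u|^4u=0\\
u(0,x)=u_0(x)
\end{cases},\qquad (t,x)\in\ro\times\rr3,
\end{equation}
whose energy is $\cE(u)=\|u\|_{\cH^1}^2+\frac13\|u\|_{L^6}^6$. The following is our main result.

\begin{theorem}\label{thm:NLS}
For every $u_0\in\cH^1(\rr3)$ the problem \eqref{eq:NLS} has a unique solution $u\in C(\ro,\cH^1)\cap L^4_{\rm loc}(\ro,L^\infty)$. It depends continuously on $u_0$, conserves mass and energy, and satisfies
\begin{equation*}
\sup_{t\in\ro}\|u\|_{L^4([t,t+1],L^\infty)}\leqs C(\cE(u_0)).
\end{equation*}
If $u_0\in\cH^r$ for an integer $r\geqs1$ then $u\in C(\ro,\cH^r)$. In particular, a solution with datum in $\cS(\rr3)$ stays in $\cS(\rr3)$ for all times.
\end{theorem}

Without potential this is the theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, which we use. The harmonic oscillator was treated by Killip, Visan and Zhang \cite{KVZ} for radial data and by Jao \cite{Jao1} in general, and potentials of quadratic growth by Jao \cite{Jao2}. For the role of the derivative loss in superquadratic problems see \cite{YZ,Carles}. With \eqref{eq:YZ} the usual iteration in $\cH^1(\rr3)$ handles $|u|^{q-1}u$ only for $q<4$. To our knowledge even local well-posedness of \eqref{eq:NLS} for small data in $\cH^1$ was open.

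The geometric reason behind Theorem \ref{thm:strichartz} is that the period of the radial motion decreases strictly with the speed. Hence few of the trajectories leaving one point arrive at another at a prescribed time. We convert this into a bound for the number of times at which a solution is large, using the Hal\'asz--Montgomery method with Huxley's subdivision \cite{Montgomery,Huxley}. Level set arguments of this type entered the theory of Strichartz estimates with Bourgain \cite{Bourgain1}. Theorem \ref{thm:NLS} is proved by Bourgain's induction on energy \cite{Bourgain2}, with Euclidean limits and an extinction property in the spirit of \cite{IP,PTW}.

\begin{remark}
We do not treat the potentials $|x|^{2k}$ with $k\geqs3$, or quartic potentials whose leading part is not radial. In the first case a wave packet of width $h^{1/2}$ spreads over a macroscopic part of its orbit in unit time. In the second case the flow need not be integrable. The optimal range of $p$ in Theorem \ref{thm:strichartz} also remains open.
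\end{remark}

Section \ref{sec:prelim} collects known semiclassical facts, and Section \ref{sec:flow} contains the analysis of the Hamilton flow. Theorems \ref{thm:prop} and \ref{thm:strichartz} are proved in Sections \ref{sec:prop} and \ref{sec:strichartz}. Section \ref{sec:local} develops the local and perturbation theory of \eqref{eq:NLS}, and Section \ref{sec:NLS} completes the proof of Theorem \ref{thm:NLS}.

\section{Preliminaries}\label{sec:prelim}

The ball with center $x$ and radius $r$ is $\rB_r(x)$, and $\la x\ra=(1+|x|^2)^{1/2}$. We set $e_x=x/|x|$ for $x\neq0$, and $e_0$ is a fixed unit vector. The inner product and norm in $L^2$ are $(\cdot,\cdot)$ and $\|\cdot\|$. Constants in $\lesssim$ and $\asymp$ may depend on $d$, $W$ and $\ep$. A quantity is $O(h^\infty)$ if it is $O(h^n)$ for every $n$, uniformly in the remaining variables. We abbreviate
\begin{equation*}
\kappa=h^{1/2-\ep},\qquad \Omega=\{z\in\rr{2d}:\ \tfrac1{64}\leqs a(z)\leqs64\}.
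\end{equation*}
By \cite[Lemma~2.4]{YZ},
\begin{equation}\label{eq:norms}
\|f\|_{\cH^r}\asymp\|\la D\ra^rf\|+\|\la x\ra^{2r}f\|,\qquad r\geqs0.
\end{equation}

We use the functional calculus of Helffer and Robert \cite[Chapter~8]{DS}. If $\psi\in C_c^\infty(\ro)$ and $h$ is small, then $\psi(A_h)=b_h(x,hD)$ with $b_h$ bounded in $\cS(\rr{2d})$. Moreover $(1-\theta\circ a)b_h=O(h^\infty)$ in $\cS(\rr{2d})$ whenever $\theta\in C_c^\infty(\ro)$ equals one near $\supp\psi$.

Fix a dyadic partition of the identity $\sum_NP_N$, $N=1,2,4,\dots$, with $P_1=\psi_0(A)$ and $P_N=\psi(N^{-2}A)$ for $N\geqs2$. Here $\psi_0,\psi\in C_c^\infty(\ro)$ are real and $\supp\psi\subseteq[\frac14,4]$. Let $\wt P_N$ be the spectral projection of $A$ onto the support of the multiplier defining $P_N$, so that $\sum\|\wt P_Nf\|^2\lesssim\|f\|^2$. Each $P_N$ has finite rank and a Schwartz kernel, so in estimates for a single $P_N$ we may assume that $h$ is small. The functional calculus and \eqref{eq:scaling} give, for all $\alpha$ and $n$,
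\begin{align}
|\partial_x^\alpha P_N(x,y)|&\lesssim N^{d+|\alpha|}\la N^{-1/2}x\ra^{-1}\la N(x-y)\ra^{-n},\label{eq:kernel}\\
\|\partial^\alpha P_Nf\|_{L^\infty}&\lesssim N^{d/2+|\alpha|}\|\wt P_Nf\|.\label{eq:bernstein}
\end{align}

It is convenient to truncate the potential. Let $\zeta\in C_c^\infty(\rr d)$ be real, radial and equal to one on $\rB_{10}(0)$, and set
\begin{equation*}
\wt V=\zeta\,(|x|^4+h^{2/3}W_h),\qquad \wt A_h=-h^2\Delta+\wt V,\qquad U(s)=e^{-is\wt A_h/h}.
\end{equation*}
If $\psi_1\in C_c^\infty((-100,100))$ then $(A_h-\wt A_h)\psi_1(A_h)=O(h^\infty)$ on $L^2$. Duhamel's formula therefore yields
\begin{equation}\label{eq:truncate}
\big\|\big(e^{-isA_h/h}-U(s)\big)\psi_1(A_h)\big\|_{L^2\to L^2}=O(h^\infty),\qquad |s|\leqs h^{-1/3}.
\end{equation}

The derivatives of order at least two of $h^{-1}\wt V(h^{1/2}x)$ are bounded uniformly in $h$. After a dilation we may thus apply two results on potentials of quadratic growth. By Fujiwara's theorem \cite{Fujiwara} there exists $s_0>0$, independent of $h$, such that
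\begin{equation}\label{eq:dispersive}
\|U(s)\|_{L^1\to L^\infty}\lesssim(h|s|)^{-d/2},\qquad 0<|s|\leqs s_0.
\end{equation}
By the phase space kernel bound of \cite{Tataru}, see also \cite{MMT}, we have for every $n$ and for $s$ in any fixed bounded interval
\begin{equation}\label{eq:gabor}
|(U(s)\fy_z,\fy_w)|\lesssim\la h^{-1/2}(w-\chi_s(z))\ra^{-n},\qquad z\in\Omega,\quad w\in\rr{2d}.
\end{equation}
Here we have used that on $\Omega$ the flow of $|\xi|^2+\wt V$ differs from $\chi_s$ by $O(h^{2/3})$ for such $s$.

Finally let $Q$ be one of the operators $A_h$, $\wt A_h$ or $x_jhD_k-x_khD_j$, and let $q$ be its symbol. Taylor's formula gives $\|(Q-q(z))^n\fy_z\|\lesssim h^{n/2}$ for $z\in\Omega$. Hence, by the spectral theorem,
\begin{equation}\label{eq:spectral}
\|\mathbf 1_{\{|Q-q(z)|>\kappa\}}\fy_z\|=O(h^\infty),\qquad z\in\Omega.
\end{equation}

\section{The Hamilton flow of the quartic oscillator}\label{sec:flow}

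The flow $\chi_s(z)=(x(s),\xi(s))$ solves $x'=2\xi$, $\xi'=-4|x|^2x$. It preserves
\begin{equation*}
E=a(x,\xi),\qquad L=x\xi^T-\xi x^T,\qquad \ell=|x|^2|\xi|^2-\la x,\xi\ra^2=\sum_{j<k}L_{jk}^2.
\end{equation*}
The matrix $L$ is antisymmetric with eigenvalues $0$ and $\pm i\sqrt\ell$. We write $\cI(z)=(E,L)$. The functions $q=|x|^2$ and $b=\la x,\xi\ra$ satisfy
\begin{equation}\label{eq:reduced}
q'=4b,\qquad b'=2E-6q^2,\qquad \ell=Eq-q^3-b^2.
\end{equation}
For fixed $E>0$ this system has a center at $(q_*,0)$, where $q_*=(E/3)^{1/2}$ and $\ell=\ell_*:=2q_*^3$. For $0\leqs\ell<\ell_*$ the level set of $\ell$ in $\{q\geqs0\}$ is a single closed orbit.

\begin{lemma}\label{lem:period}
The solutions of \eqref{eq:reduced} with $q\geqs0$ and $0\leqs\ell\leqs\ell_*$ have period
\begin{equation*}
T=\frac\pi2(3E)^{-1/4}G(r),\qquad r=\frac12\Big(1-\frac\ell{\ell_*}\Big),\qquad G(r)={}_2F_1\big(\tfrac16,\tfrac56;1;r\big).
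\end{equation*}
Thus $T$ is a smooth function on $\Omega$. There exists $c>0$ such that
\begin{equation}\label{eq:twist}
\partial_\sigma T(y,\sigma\omega)\leqs-c\sigma,\qquad \sigma>0,\quad|\omega|=1,\quad(y,\sigma\omega)\in\Omega.
\end{equation}
\end{lemma}

\begin{proof}
For $\ell<\ell_*$ the period is $\frac12\int(Eq-q^3-\ell)^{-1/2}\dd q$, taken between the two nonnegative roots. The substitution $q=2q_*\cos(\frac\pi3+\frac{2\vartheta}3)$ gives $Eq-q^3-\ell=2\ell_*(r-\sin^2\vartheta)$. Setting $\sin\vartheta=\sqrt r\sin\tau$ and discarding the odd part of the integrand, we find that the period is
\begin{equation*}
\frac1{2\sqrt{3q_*}}\int_{-\pi/2}^{\pi/2}\frac{\cos(2\vartheta/3)}{\cos\vartheta}\,\dd\tau.
\end{equation*}
The integrand equals ${}_2F_1(\frac16,\frac56;\frac12;r\sin^2\tau)$, and termwise integration gives the formula.

The Taylor coefficients $c_n>0$ of $G$ satisfy $(n+1)c_{n+1}-nc_n=\frac5{36}c_n/(n+1)$. Hence $0\leqs(1-r)G'\leqs\frac5{36}G$. It follows that $\partial_\ell T\leqs0$ and
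\begin{equation*}
E\,\partial_E\log T=-\frac14+\frac34(1-2r)\frac{G'(r)}{G(r)}\leqs-\frac14+\frac5{48}<0.
\end{equation*}
Along the ray we have $\partial_\sigma E=2\sigma$ and $\partial_\sigma\ell\geqs0$, which proves \eqref{eq:twist}.
\end{proof}

In the next lemma a $d\times d$ matrix $R$ acts on phase space by $R(x,\xi)=(Rx,R\xi)$.

\begin{lemma}\label{lem:return}
There are smooth real functions $\alpha,\beta$ on $\Omega$ with $\alpha^2+\beta^2\ell=1$ such that $R=\alpha+\beta L$ has norm at most one and
\begin{equation}\label{eq:return}
\chi_{s+nT(z)}(z)=R(z)^n\chi_s(z),\qquad z\in\Omega,\quad s\in\ro,\quad n\in\no.
\end{equation}
For $z,w\in\Omega$ we have
\begin{align}
|T(z)-T(w)|+|R(z)-R(w)|&\lesssim|\cI(z)-\cI(w)|,\label{eq:lipI}\\
|\chi_s(z)-\chi_s(w)|&\lesssim(1+|s|)|z-w|.\label{eq:lipflow}
\end{align}
\end{lemma}

\begin{proof}
Let $Z$ be the $2\times d$ matrix with rows $x$ and $\xi$. Then $Z(s)=M(s)Z(0)$, where $M(s)\in\mathrm{SL}(2,\ro)$ is the fundamental matrix of the $T$-periodic system with coefficient matrix $\left(\begin{smallmatrix}0&2\\-4q(s)&0\end{smallmatrix}\right)$. The matrix
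\begin{equation*}
K=ZZ^T\begin{pmatrix}0&-1\\1&0\end{pmatrix}=\begin{pmatrix}b&-q\\E-q^2&-b\end{pmatrix}
\end{equation*}
is $T$-periodic and satisfies $K(s)=M(s)K(0)M(s)^{-1}$. So $M(T)$ commutes with $K(0)$. Since $K(0)$ is nonzero and traceless, $M(T)=\alpha+\beta K(0)$ with uniquely determined $\alpha,\beta$. They are smooth functions of the initial values $(q,b,E)$, and $\det M(T)=1$ gives $\alpha^2+\beta^2\ell=1$. The matrix $R$ is normal with eigenvalues $\alpha$ and $\alpha\pm i\beta\sqrt\ell$, so its norm is at most one. The rows of $KZ$ are $Lx$ and $L\xi$. Hence $\chi_T(z)=Rz$, and \eqref{eq:return} follows from $M(s+nT)=M(s)M(T)^n$.

Moving the initial point along its orbit conjugates $M(T)$ and $K(0)$ by the same matrix. Thus $f=\alpha$ or $\beta$ is a first integral of \eqref{eq:reduced}, and $f=\wt f(E,\ell)$. For $0<\ell<\ell_*$ we have
\begin{equation*}
\nabla_{q,b}f=\partial_\ell\wt f\,(E-3q^2,-2b),\qquad \partial_Ef=\partial_E\wt f+q\,\partial_\ell\wt f.
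\end{equation*}
The gradient of a first integral vanishes at the nondegenerate center, and $|(E-3q^2,-2b)|\asymp|(q-q_*,b)|$. Therefore $\partial_\ell\wt f$ and $\partial_E\wt f$ are bounded. Since $\ell_*$ increases with $E$, any two admissible pairs $(E,\ell)$ are joined by two admissible segments parallel to the axes, so $\wt f$ is Lipschitz. Together with Lemma \ref{lem:period} this proves \eqref{eq:lipI}.

For \eqref{eq:lipflow} we may assume $s\geqs0$ by time reversal. Let $n$ be the integer part of $s/T(z)$. Then $\chi_s(w)=R(w)^n\chi_{s-nT(w)}(w)$, and likewise for $z$. Both $|R(z)^n-R(w)^n|$ and $n|T(z)-T(w)|$ are $O(n|z-w|)$, and $s-nT(z)$ is bounded. This gives \eqref{eq:lipflow}.
\end{proof}

We now estimate the set of momenta that lead from one given point to another. The following elementary bound uses polynomial approximation as in \cite{Yomdin}.

\begin{lemma}\label{lem:sublevel}
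Let $k\geqs1$ and $0<\gamma\leqs1$. If $f$ is real and $|f^{(k+1)}|\leqs B$ on an interval of length at most one, then
\begin{equation*}
|\{|f|\leqs\rho,\ |f'|\geqs\gamma\}|\leqs C_{k,B}\,\rho\,\gamma^{-1-1/k},\qquad \rho>0.
\end{equation*}
\end{lemma}

\begin{proof}
Divide the interval into $O(\gamma^{-1/k})$ pieces, on each of which $|f'-g|\leqs\gamma/4$ for a polynomial $g$ of degree less than $k$. In one piece $\{|f'|\geqs\gamma\}\subseteq\{|g|\geqs3\gamma/4\}$, and the latter set consists of at most $2k$ intervals. On each of them $|f'|\geqs\gamma/2$, so $\{|f|\leqs\rho\}$ meets it in measure at most $4\rho/\gamma$.
\end{proof}

\begin{lemma}\label{lem:ray}
There exists $C_0\geqs256$ with the following property. Let $x,y\in\rr d$, $|\omega|=1$, $\rho>0$, $0<\mu,\nu\leqs16$ and $|s|\geqs C_0/(\mu\nu)$. Write $(x(s),\xi(s))=\chi_s(y,\sigma\omega)$. Then the set of $\sigma\in[\nu/4,4\nu]$ such that
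\begin{equation}\label{eq:ray}
(y,\sigma\omega)\in\Omega,\qquad|x(s)-x|\leqs\rho,\qquad|\la e_x,\xi(s)\ra|\geqs\mu/8
\end{equation}
has measure $\lesssim\nu\rho(\mu\nu)^{-1-\ep}$.
\end{lemma}

\begin{proof}
We may assume $s>0$, and also $\rho\leqs c_1\mu\nu$ with $c_1$ small, since otherwise the bound is trivial. The motion takes place in a plane containing $y$ and $\omega$. Let $J$ be the antisymmetric matrix that rotates this plane by a right angle and vanishes on its orthogonal complement. On the plane, $R(y,\sigma\omega)=e^{\Phi(\sigma)J}$, where all derivatives of $\Phi$ are bounded uniformly in $y$ and $\omega$.

The first condition in \eqref{eq:ray} defines a subinterval of $[\nu/4,4\nu]$. Split it into $O(\nu s)$ intervals of length at most $1/s$. On each of them there is an integer $n\asymp s$ such that $s-nT(y,\sigma\omega)$ stays bounded. By \eqref{eq:return} we have $x(s)=e^{n\Phi J}x(s-nT)$. Consequently $|\partial_\sigma^jx(s)|\lesssim s^j$ for each $j$, and
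\begin{equation*}
\partial_\sigma x(s)=n\Phi'Jx(s)-2n(\partial_\sigma T)\xi(s)+O(1).
\end{equation*}
Let $f(\sigma)=\la e_x,x(s)-x\ra$. Since $\la e_x,Jx\ra=0$, we obtain from \eqref{eq:twist}, at points where \eqref{eq:ray} holds,
\begin{equation*}
|f|\leqs\rho,\qquad|f'|\geqs cs\mu\nu-Cs\rho-C\gtrsim s\mu\nu,
\end{equation*}
provided $c_1$ is small and $C_0$ is large. We apply Lemma \ref{lem:sublevel} in the variable $s\sigma$, with $k\geqs1/\ep$. Each interval contributes $O(s^{-1}\rho(\mu\nu)^{-1-\ep})$, and the claim follows.
\end{proof}

We also need a qualitative statement that includes bounded times.

\begin{lemma}\label{lem:nofocus}
Fix $\mu>0$ and write $(x(s),\xi(s))=\chi_s(y,\eta)$. The measure of
\begin{equation*}
\{\eta:\ (y,\eta)\in\Omega,\ |\eta|\geqs\mu,\ |x(s)-x|\leqs\rho,\ |\la e_x,\xi(s)\ra|\geqs\mu\}
\end{equation*}
tends to zero as $\rho\to0$, uniformly for $x,y\in\rr d$ and $|s|\geqs s_0$.
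\end{lemma}

\begin{proof}
When $|s|$ exceeds a constant depending on $\mu$, this follows from Lemma \ref{lem:ray} in polar coordinates. Suppose that it fails for bounded $s$. By compactness and Fatou's lemma there exist $x$, $y$ and $s\neq0$ such that $x(s)=x$ for a set of $\eta$ of positive measure. The flow is real analytic, so $x(s)=x$ for all $\eta\in\rr d$.

Now take $\eta=\sigma e_y$. The motion is an oscillation on a line with amplitude $E^{1/4}$ and period $\asymp E^{-1/4}$. Its phase at time $s$ is continuous in $\sigma$ and unbounded as $\sigma\to\infty$. Hence $|x(s)|=E^{1/4}$ for some arbitrarily large $\sigma$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:prop}}\label{sec:prop}

By \eqref{eq:spectral} and \eqref{eq:truncate} we may replace $e^{-isA_h/h}$ by $U(s)$, and by complex conjugation we may assume $0\leqs s\leqs h^{-1/3}$. Set $\kappa_s=\kappa+h^{2/3}s$, or $\kappa_s=\kappa$ if $W$ is radial. We first show that the integrals of motion are almost conserved.

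\begin{lemma}\label{lem:actions}
There exists $C_1>0$ such that $(U(s')\fy_z,\fy_w)=O(h^\infty)$ whenever $0\leqs s'\leqs s$, $z,w\in\Omega$ and $|\cI(w)-\cI(z)|\geqs C_1\kappa_s$.
\end{lemma}

\begin{proof}
The operator $\wt A_h$ commutes with $U(s')$, and its symbol is $a+O(h^{2/3})$ on $\Omega$. So \eqref{eq:spectral} gives the conclusion if $|a(w)-a(z)|\geqs3\kappa$.

Next let $Q=x_jhD_k-x_khD_j$, whose spectrum is $h\mathbf Z$. If $W$ is radial then $Q$ commutes with $U(s')$ and the same argument applies. In general we write $\wt A_h=A_0+B$ with $B=h^{2/3}\zeta W_h$, so that $A_0$ commutes with $Q$. The function $B$ is a trigonometric polynomial of degree at most two in the polar angle of the $(x_j,x_k)$-plane. Multiplication by $B$ thus shifts the eigenvalues of $Q$ by at most $2h$.

The $n$th term of the Dyson series of $U(s')$ with respect to $A_0$ shifts them by at most $2hn$. Its norm is at most $(\|B\|_{L^\infty}s/h)^n/n!$, which is bounded by $e^{-n}$ when
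\begin{equation*}
n\geqs n_0:=\big(e^2\|B\|_{L^\infty}s+\kappa\big)/h.
\end{equation*}
These terms add up to $O(h^\infty)$, and $2hn_0\lesssim\kappa_s$. By \eqref{eq:spectral} the conclusion holds if $|L_{jk}(w)-L_{jk}(z)|\geqs C\kappa_s$ with $C$ large.
\end{proof}

\textit{Proof of Theorem \ref{thm:prop}.}
Let $S\subseteq\Omega$ be measurable, let $0\leqs s'\leqs\max_\Omega T$, and let $S'$ be the $\kappa$-neighborhood of $\chi_{s'}(S)$. For $\|f\|\leqs1$ we write $f=\cV^*\mathbf 1_S\cV f+\cV^*(1-\mathbf 1_S)\cV f$. We apply \eqref{eq:gabor} to the first term and unitarity to the second, and obtain
\begin{equation}\label{eq:step}
\|\cV U(s')f\|_{L^2(\rr{2d}\setminus S')}\leqs\|\cV f\|_{L^2(\rr{2d}\setminus S)}+O(h^\infty).
\end{equation}
The constant in front of the right hand norm is one, so errors only add up when \eqref{eq:step} is iterated.

Let $T=T(z)$ and $R=R(z)$. For integers $0\leqs j\leqs s/T$ define
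\begin{equation*}
S_j=\{w\in\Omega:\ |\cI(w)-\cI(z)|\leqs C_1\kappa_s,\ |w-R^jz|\leqs C_2(j+1)\kappa_s\},
\end{equation*}
and let $\delta_j$ be the norm of $\cV U(jT)\fy_z$ in $L^2(\rr{2d}\setminus S_j)$. If $w\in S_j$ then \eqref{eq:return} and \eqref{eq:lipI} give
\begin{equation*}
\chi_T(w)=\chi_{T(w)}(w)+O(\kappa_s)=R(w)w+O(\kappa_s)=Rw+O(\kappa_s),
\end{equation*}
with constants independent of $j$ and $C_2$. Since $R$ has norm at most one, we can fix $C_2\geqs1$ so that the $\kappa$-neighborhood $S_j'$ of $\chi_T(S_j)$ lies in
\begin{equation*}
\{w\in\Omega:\ |w-R^{j+1}z|\leqs C_2(j+2)\kappa_s\}.
\end{equation*}
By Lemma \ref{lem:actions}, $\cV U((j+1)T)\fy_z=O(h^\infty)$ on $S_j'\setminus S_{j+1}$. Together with \eqref{eq:step} this gives $\delta_{j+1}\leqs\delta_j+O(h^\infty)$. Likewise $\delta_0=O(h^\infty)$.

Let $n\lesssim h^{-1/3}$ be the integer part of $s/T$. Then $\delta_n=O(h^\infty)$ and $R^nz=\chi_{nT}(z)$. One more application of \eqref{eq:step}, with $s'=s-nT$, shows that $\cV U(s)\fy_z$ is $O(h^\infty)$ in $L^2$ outside a ball with center $\chi_s(z)$ and radius $\lesssim(1+s)\kappa_s\lesssim\rho(s)$.
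\qed

\medskip

Since $\cV\fy_w$ is $O(h^\infty)$ in $L^2$ outside $\rB_\kappa(w)$, we get for $z$ and $s$ as in Theorem \ref{thm:prop}, and some $C_3>0$,
\begin{equation}\label{eq:matrix}
(U(s)\fy_z,\fy_w)=O(h^\infty)\qquad\text{if}\quad|w-\chi_s(z)|\geqs C_3\rho(s).
\end{equation}

\section{Proof of Theorem \ref{thm:strichartz}}\label{sec:strichartz}

For $y\in\rr d$ and $m\in\cS(\rr d)$ set
\begin{equation*}
g_{y,m}(x)=h^{-d/2}\check m\Big(\frac{x-y}h\Big),\qquad \check m(x)=(2\pi)^{-d/2}\int e^{i\la x,\xi\ra}m(\xi)\,\dd\xi.
\end{equation*}
Then $\|g_{y,m}\|=\|m\|$ and $(f,g_{y,m})=(2\pi h)^{d/2}\,\overline m(hD)f(y)$. The first lemma bounds the amplitude for passing from $y$ to $x$ by classical probabilities.

\begin{lemma}\label{lem:transport}
Let $m$ and $m'$ be supported where $\frac18\leqs a(y,\cdot)\leqs8$ and $\frac18\leqs a(x,\cdot)\leqs8$ respectively, and suppose $|\partial^\alpha m|+|\partial^\alpha m'|\lesssim h^{-|\alpha|/4}$ for all $\alpha$. Let $S$ and $S'$ be the $\kappa$-neighborhoods of their supports. With a sufficiently large constant $C_4$ define
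\begin{align*}
\Pi&=\{\eta\in S:\ \dist(\chi_s(y,\eta),\{x\}\times S')\leqs C_4\rho(s)\},\\
\Pi'&=\{\xi\in S':\ \dist(\chi_{-s}(x,\xi),\{y\}\times S)\leqs C_4\rho(s)\}.
\end{align*}
Then for $|s|\leqs h^{-1/3}$
\begin{equation*}
|(U(s)g_{y,m},g_{x,m'})|\leqs\|m\|_{L^\infty}\|m'\|_{L^\infty}|\Pi|^{1/2}|\Pi'|^{1/2}+O(h^\infty).
\end{equation*}
\end{lemma}

\begin{proof}
Let $g=g_{y,m}$. The two marginals of $|\cV g|^2$ are the convolutions of $|g|^2$ and of $|m|^2$ with a Gaussian probability density of width $h^{1/2}$. Moreover $|g(x')|\lesssim h^{-d/2}\la h^{-3/4}(x'-y)\ra^{-n}$ for every $n$. Hence $g=g_1+g_2+O(h^\infty)$ in $L^2$, where
\begin{equation*}
g_1=\cV^*\mathbf 1_{\rB_\kappa(y)\times\Pi}\cV g,\qquad g_2=\cV^*\mathbf 1_{\rB_\kappa(y)\times(S\setminus\Pi)}\cV g,
\end{equation*}
and $\|g_1\|\leqs\|m\|_{L^\infty}|\Pi|^{1/2}$. We split $g_{x,m'}$ into $g_1'$ and $g_2'$ in the same way.

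If $z\in\rB_\kappa(y)\times(S\setminus\Pi)$ and $w\in\rB_\kappa(x)\times S'$, then \eqref{eq:lipflow} gives $|w-\chi_s(z)|\geqs C_3\rho(s)$ when $C_4$ is large. So $(U(s)g_2,g_1'+g_2')=O(h^\infty)$ by \eqref{eq:matrix}. Symmetrically $(g_1,U(-s)g_2')=O(h^\infty)$. The remaining term is at most $\|g_1\|\|g_1'\|$.
\end{proof}

Lemma \ref{lem:ray} deteriorates for slow trajectories and for those with small radial momentum, so we decompose according to these two quantities. Let $\theta\in C_c^\infty((\frac18,8))$ be real and equal to one near $[\frac15,5]$, and set $m_y(\xi)=\theta(a(y,\xi))$. Let $\phi\in C_c^\infty((-2,2))$ take values in $[0,1]$ and equal one on $[-1,1]$, and set $\phi_1(r)=\phi(r)-\phi(2r)$. Let $\mu_0$ be the power of two with $h^{2/9}\leqs\mu_0<2h^{2/9}$. Then $m_y$ is the sum of the \emph{bottom piece} $m_y\phi(\la e_y,\xi\ra/\mu_0)$ and the \emph{regular pieces}
\begin{equation*}
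m_y(\xi)\,\phi_1(\la e_y,\xi\ra/\mu)\,\phi_1(|\xi|/\nu),\qquad \mu,\nu\in2^{\mathbf Z},\quad\mu_0<\mu\leqs4\nu\leqs16.
\end{equation*}
To the bottom piece we assign the values $\mu=\mu_0$ and $\nu=2$.

A piece $m$ is supported where $|\la e_y,\xi\ra|\leqs2\mu$ and $|\xi|\leqs2\nu$. A derivative in the direction $e_y$ costs a factor $\mu^{-1}$, and an orthogonal derivative costs $\nu^{-1}$. Therefore
\begin{equation}\label{eq:pieces}
\|m\|^2\lesssim\mu\nu^2,\qquad\|\check m\|_{L^1}\lesssim1,\qquad\|e^{i\tau\Delta}\check m\|_{L^\infty}\lesssim\mu\la\tau\ra^{-1}.
\end{equation}
For the last bound we apply the free dispersive estimate in the $d-1\geqs2$ variables orthogonal to $e_y$, and integrate trivially in $\la e_y,\xi\ra$.

We now fix one piece, of the same type for every $y$, and write $g_y$ for the corresponding function $g_{y,m}$.

\begin{lemma}\label{lem:gram}
Let $\Gamma(s)=\sup_{x,y}|(U(s)g_y,g_x)|$.
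\begin{itemize}
\item[(i)] If $\cT\subseteq[-s_0,s_0]$ is $h$-separated then $\sum_{s\in\cT}\Gamma(s)\lesssim\mu^{3/4}$.
\item[(ii)] For a regular piece, $\Gamma(s)\lesssim\rho(s)\,\nu\,(\mu\nu)^{-\ep}$ when $C_0/(\mu\nu)\leqs|s|\leqs h^{-1/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\tau=|s|/h$. From \eqref{eq:dispersive} and \eqref{eq:pieces} we get $\Gamma(s)\lesssim\tau^{-d/2}$. For small $\tau$ we compare with the free evolution. We have $\||x-y|e^{ish\Delta}g_y\|\lesssim h\mu^{1/2}(\tau+\mu^{-1})$, and $\wt V$ is uniformly Lipschitz. Duhamel's formula gives
\begin{equation*}
\|U(s)g_y-e^{-is\wt V(y)/h}e^{ish\Delta}g_y\|\lesssim h\mu^{1/2}\tau(\tau+\mu^{-1}).
\end{equation*}
With \eqref{eq:pieces} this yields $\Gamma(s)\lesssim\mu\la\tau\ra^{-1}+h\mu\tau(\tau+\mu^{-1})$. We use this bound for $\tau\leqs1+\mu^{-3/2}$ and the first bound otherwise. Since $\mu\geqs h^{2/9}$,
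\begin{equation*}
\sum_{s\in\cT}\Gamma(s)\lesssim\mu\log(2+\mu^{-1})+\mu\,h\mu^{-9/2}+\mu^{3/4}\lesssim\mu^{3/4}.
\end{equation*}

(ii) If $C_4\rho(s)\geqs\mu/8$ then $\Gamma(s)\lesssim\mu\nu^2$ suffices. Otherwise we apply Lemma \ref{lem:transport}. As $\kappa$ is much smaller than $\mu$, every $\eta=\sigma\omega\in\Pi$ with $\sigma=|\eta|$ satisfies $\sigma\in[\nu/4,4\nu]$, $|\la e_y,\omega\ra|\lesssim\mu/\nu$, and \eqref{eq:ray} with $\rho=C_4\rho(s)$. Polar coordinates and Lemma \ref{lem:ray} give
\begin{equation*}
|\Pi|\lesssim\frac\mu\nu\,\nu^{d-1}\,\nu\rho(s)(\mu\nu)^{-1-\ep}\lesssim\rho(s)\,\nu\,(\mu\nu)^{-\ep}.
\end{equation*}
The same holds for $\Pi'$. The right hand side is $\gtrsim h$, so it absorbs the error $O(h^\infty)$.
\end{proof}

The next result counts the times at which a solution can be large.

\begin{lemma}\label{lem:large}
Let $\|f\|\leqs1$, let $\delta>0$, and let $\cT\subseteq[0,h^{-1/3}]$ be $h$-separated. Suppose that for each $s\in\cT$ there is a point $y_s$ with $|(U(s)f,g_{y_s})|\geqs\delta$. Then $\#\cT\lesssim\delta^{-7/2-2\ep}$.
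\end{lemma}

\begin{proof}
By \eqref{eq:pieces} we may assume
\begin{equation}\label{eq:delta}
\delta^2\lesssim\mu\nu^2.
\end{equation}
Schur's test for the Gram matrix of the vectors $U(-s)g_{y_s}$ shows that every nonempty $\cT'\subseteq\cT$ satisfies
\begin{equation}\label{eq:halasz}
\delta^2\,\#\cT'\leqs\max_{s\in\cT'}\sum_{s'\in\cT'}\Gamma(s-s').
\end{equation}
We first apply this in each window $[js_0,(j+1)s_0)$. Lemma \ref{lem:gram}~(i) gives
\begin{equation}\label{eq:count1}
\#\cT\lesssim h^{-1/3}\mu^{3/4}\delta^{-2}.
\end{equation}
For the bottom piece the right hand side is $\asymp h^{-1/6}\delta^{-2}$, and $\delta\lesssim h^{1/9}$. Hence $\#\cT\lesssim\delta^{-7/2}$ in that case.

Now consider a regular piece. Set
\begin{equation*}
\Theta=\delta^{2+2\ep}/\nu\lesssim1,\qquad s_1=c\min\big(\Theta/\kappa,\ \Theta^{1/2}h^{-1/3}\big).
\end{equation*}
By \eqref{eq:delta} we have $(\mu\nu)^{-\ep}\lesssim\delta^{-2\ep}$. So if $c>0$ is small, Lemma \ref{lem:gram}~(ii) gives $\Gamma(s)\leqs\delta^2/2$ for $C_0/(\mu\nu)\leqs|s|\leqs s_1$.

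Distribute the windows into $O(1/(\mu\nu))$ classes, so that distinct windows in one class are at distance at least $C_0/(\mu\nu)$. Let $\cT'$ consist of the points of $\cT$ that lie in one class and in one interval of length $s_1$. Then \eqref{eq:halasz} gives
\begin{equation*}
\delta^2\,\#\cT'\leqs C\mu^{3/4}+\tfrac12\delta^2\,\#\cT',
\end{equation*}
that is $\#\cT'\lesssim\mu^{3/4}\delta^{-2}$. Summing over classes and intervals we obtain
\begin{equation*}
\#\cT\lesssim\frac{1+h^{-1/3}/s_1}{\mu\nu}\,\mu^{3/4}\delta^{-2}
\lesssim\mu^{-1/4}h^{1/6-\ep}\delta^{-4-2\ep}+(\mu\nu^2)^{-1/4}\delta^{-3-\ep}.
\end{equation*}
The second term is $\lesssim\delta^{-7/2-\ep}$ by \eqref{eq:delta}. If the first term is the larger one, we take its geometric mean with \eqref{eq:count1}, with weights $\frac34$ and $\frac14$. This gives
\begin{equation*}
\#\cT\lesssim h^{1/24-3\ep/4}\delta^{-7/2-3\ep/2},
\end{equation*}
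which is enough since $\ep\leqs\frac1{18}$.
\end{proof}

\begin{proposition}\label{prop:dyadic}
If $\frac72<p\leqs\infty$ then
\begin{equation*}
\|e^{-itA}P_Nf\|_{L^p([0,1],L^\infty)}\lesssim N^{d/2-2/p}\|\wt P_Nf\|.
\end{equation*}
\end{proposition}

\begin{proof}
For $p=\infty$ this is \eqref{eq:bernstein}. Otherwise choose $\ep$ so that $\gamma=p-\frac72-2\ep>0$. By \eqref{eq:scaling} it suffices to show that $u(s)=e^{-isA_h/h}\psi(A_h)f$, with $\|f\|\leqs1$, satisfies
\begin{equation}\label{eq:goal}
h^{d/2}\|u\|_{L^p([0,h^{-1/3}],L^\infty)}\lesssim h^{1/p}.
\end{equation}
The functional calculus gives $u(s)=(\theta\circ a)(x,hD)u(s)+O(h^\infty)$ in $L^\infty$. Using \eqref{eq:truncate} we get
\begin{equation*}
(2\pi h)^{d/2}u(s,y)=(U(s)u(0),g_{y,m_y})+O(h^\infty).
\end{equation*}
For each piece let $\Psi(s)=\sup_y|(U(s)u(0),g_y)|\lesssim\mu^{1/2}$. Applying Lemma \ref{lem:large} to a maximal $h$-separated subset of $\{\Psi>\delta\}$, we find $|\{\Psi>\delta\}|\lesssim h\delta^{-7/2-2\ep}$. Hence
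\begin{equation*}
\int_0^{h^{-1/3}}\Psi(s)^p\,\dd s\lesssim h\int_0^{C\mu^{1/2}}\delta^{\gamma-1}\,\dd\delta\lesssim h\mu^{\gamma/2}.
\end{equation*}
There are $O(\log(2+\mu^{-1}))$ pieces for each dyadic $\mu$, so the triangle inequality gives \eqref{eq:goal}.
\end{proof}

To sum over $N$ we use the $J$-method description of $L^p=(L^{p_0},L^\infty)_{1-p_0/p,\,p}$, see \cite[Chapters~3 and~5]{BL}. It shows that for $1\leqs p_0<p<\infty$ and functions $f_N$ on an interval,
\begin{equation}\label{eq:sum}
\Big\|\sum_Nf_N\Big\|_{L^p}^p\lesssim\sum_N\Big(N^{2/p_0-2/p}\|f_N\|_{L^{p_0}}+N^{-2/p}\|f_N\|_{L^\infty}\Big)^p.
\end{equation}

\textit{Proof of Theorem \ref{thm:strichartz}.}
Apply \eqref{eq:sum} to $f_N(t)=\|e^{-itA}P_Nf\|_{L^\infty}$ with $\frac72<p_0<p$. By Proposition \ref{prop:dyadic} the right hand side is $\lesssim\sum_N(N^{d/2-2/p}\|\wt P_Nf\|)^p\lesssim\|f\|_{\cH^{d/2-2/p}}^p$.
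\qed

\medskip

The same tools show that a point singularity does not refocus within a short fixed time.

\begin{proposition}\label{prop:extinction}
For every $\gamma>0$ there exist $K,t_*>0$ such that, for all $N$,
\begin{equation*}
\|e^{-itA}P_N\|_{L^1\to L^\infty}\leqs\gamma N^d,\qquad KN^{-2}\leqs|t|\leqs t_*.
\end{equation*}
\end{proposition}

\begin{proof}
The condition on $t$ forces $N^2\geqs K/t_*$, so $h$ is as small as we wish. Let $\psi_1\in C_c^\infty((\frac15,5))$ equal one on $\supp\psi$. By the functional calculus and \eqref{eq:truncate}, the kernel of $e^{-isA_h/h}\psi(A_h)=\psi_1(A_h)e^{-isA_h/h}\psi(A_h)$ equals
\begin{equation*}
(2\pi h)^{-d}(U(s)g_{y,m},g_{x,m'})+O(h^\infty).
\end{equation*}
Here $m$ and $m'$ have uniformly bounded derivatives and supports as in Lemma \ref{lem:transport}. We must show that the inner product is uniformly small.

If $Kh\leqs|s|\leqs s_0$ it is $O(K^{-d/2})$ by \eqref{eq:dispersive}. Let $s_0\leqs|s|\leqs t_*h^{-1/3}$. Multiply $m$ by $1-\phi(\la e_y,\xi\ra/(2\mu))$ and $m'$ by $1-\phi(\la e_x,\xi\ra/(2\mu))$, where $\mu>0$ is small and independent of $h$. This changes the inner product by $O(\mu^{1/2})$. Since $\rho(s)\leqs2h^{1/6-\ep}+t_*^2$, Lemmas \ref{lem:transport} and \ref{lem:nofocus} show that the modified inner product tends to zero uniformly as $h,t_*\to0$.
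\end{proof}

\begin{remark}\label{rem:p}
For $d=3$ and constant $W$, the estimate \eqref{eq:strichartz} fails when $p<\frac83$. Indeed let $v(r)/(\sqrt{4\pi}\,r)$ be a normalized real radial eigenfunction, so that $-v''+r^4v=\lambda v$. Multiplication by $v'$ gives $v'(0)^2=4\int r^3v^2\,\dd r$. The virial identity gives $\int r^4v^2\,\dd r=\lambda/3$, and \eqref{eq:norms} gives $\int r^8v^2\,\dd r\lesssim\lambda^2$. By H\"older's inequality $|v'(0)|\gtrsim\lambda^{3/8}$, whereas the right hand side of \eqref{eq:strichartz} is $\asymp\lambda^{3/4-1/p}$.
\end{remark}

\begin{remark}\label{rem:twist}
Growth conditions alone do not imply \eqref{eq:strichartz}. There is a potential with $V\asymp\la x\ra^4$ and $|\partial^\alpha V|\lesssim\la x\ra^{4-|\alpha|}$ that equals $R^2|x|^2$ for $R/4\leqs|x|\leqs4R$ and $R=100^j$, $j\geqs1$. For $N=R^2$ the rescaled operator is $-h^2\Delta+|x|^2$ on $\frac14\leqs|x|\leqs4$. Let $|y|=1$, and let $m\neq0$ be supported near a unit vector orthogonal to $y$. The harmonic oscillator evolution of $g_{y,m}$ is periodic, and it is $O(h^\infty)$ in $\cS$ outside $\frac12\leqs|x|\leqs2$. By Duhamel's formula it approximates the true evolution. The solution thus refocuses $\asymp N^{1/2}$ times, and the loss $N^{1/(2p)}$ in \eqref{eq:YZ} does occur.
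\end{remark}

\section{Local well-posedness and perturbations}\label{sec:local}

From now on $d=3$ and $F(u)=|u|^4u$. Let $J$ be a compact interval of length at most one. We write $S(J)=L^4(J,L^\infty)$, and for $u\in C(J,\cH^1)$ we set
\begin{align*}
\|u\|_{Y(J)}&=\|u\|_{L^\infty(J,\cH^1)}+\|(\partial_t+iA)u\|_{L^1(J,\cH^1)},\\
[u]_J&=\sup_NN^{-1/2}\|P_Nu\|_{L^\infty(J\times\rr3)}.
\end{align*}
A \emph{solution} on $J$ is a function in $C(J,\cH^1)\cap S(J)$ that satisfies the equation in \eqref{eq:NLS}. A \emph{linear wave} is a function $e^{-itA}f$ with $f\in\cH^1$.

\begin{lemma}\label{lem:refined}
For $\delta>0$ let $u^\delta=\sum_N\min(|P_Nu|,\delta N^{1/2})$. Then
\begin{equation*}
\|u\|_{S(J)}\lesssim\|u\|_{Y(J)},\qquad\|u^\delta\|_{S(J)}\lesssim\delta^{1/19}\|u\|_{Y(J)}^{18/19}.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $t_0\in J$ and let $c_N=\|\wt P_Nu(t_0)\|_{\cH^1}+\|\wt P_N(\partial_t+iA)u\|_{L^1(J,\cH^1)}$. Minkowski's inequality gives $\sum c_N^2\lesssim\|u\|_{Y(J)}^2$. By Duhamel's formula and Proposition \ref{prop:dyadic},
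\begin{equation*}
\|P_Nu\|_{L^p(J,L^\infty)}\lesssim c_NN^{1/2-2/p},\qquad \tfrac72<p\leqs\infty.
\end{equation*}
The first claim follows from \eqref{eq:sum}. For the second let $f_N(t)=\|P_Nu(t)\|_{L^\infty}^{18/19}(\delta N^{1/2})^{1/19}$. The cases $p=\frac{18}5$ and $p=\infty$ give
\begin{equation*}
\|f_N\|_{L^{p_0}}\lesssim\delta^{1/19}c_N^{18/19}N^{1/2-2/p_0},\qquad p_0=\tfrac{19}5\ \text{or}\ \infty.
\end{equation*}
We conclude by \eqref{eq:sum} with $p=4$, since $4\cdot\frac{18}{19}\geqs2$.
\end{proof}

By \eqref{eq:norms}, the chain rule and the Gagliardo--Nirenberg inequalities, we have for $r\in\no$
\begin{align}
\|F(u)\|_{\cH^r}&\lesssim\|u\|_{L^\infty}^4\|u\|_{\cH^r},\label{eq:tame}\\
\|F(u)-F(v)\|_{L^1(J,\cH^1)}&\lesssim(\|u\|_{S}+\|v\|_{S})^3(\|u\|_{Y}+\|v\|_{Y})\|u-v\|_{Y},\label{eq:difference}
\end{align}
where $S=S(J)$ and $Y=Y(J)$, and the second estimate also uses Lemma \ref{lem:refined}. In particular every solution on $J$ belongs to $Y(J)$.

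\begin{proposition}\label{prop:local}
For $u_0\in\cH^1$ the problem \eqref{eq:NLS} has a unique maximal solution. On compact subintervals of its lifespan it depends continuously on $u_0$. It conserves mass and energy, and it is continuous with values in $\cH^r$ if $u_0\in\cH^r$ for an integer $r\geqs1$. Its $L^4_tL^\infty_x$ norm is infinite near any finite endpoint of the lifespan.
\end{proposition}

\begin{proof}
Let $\|u_0\|_{\cH^1}\leqs B$ and let $\eta>0$ be small in terms of $B$. Choose $J\ni0$ so that $\|e^{-itA}u_0\|_{S(J)}\leqs\eta$. By \eqref{eq:tame} and \eqref{eq:difference}, Duhamel's map is a contraction on $\{\|u\|_{Y(J)}\leqs2B,\ \|u\|_{S(J)}\leqs2\eta\}$. Uniqueness and continuous dependence follow from \eqref{eq:difference} on intervals where the $S$ norms are small.

Suppose that the $S$ norm is finite up to a finite endpoint. Then \eqref{eq:tame} and Gronwall's inequality give $F(u)\in L^1_t\cH^1$. So $u$ has a limit in $\cH^1$ at the endpoint and can be continued. For $r\geqs2$ the space $\cH^r$ is an algebra, so data in $\cH^r$ have a local solution in $\cH^r$. By \eqref{eq:tame} it persists as long as the $S$ norm is finite. The conservation laws hold for data in $\cS$ by differentiation, and in general by approximation.
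\end{proof}

We need to perturb solutions by linear waves that are spread out but not small in $\cH^1$. The key is the following bilinear estimate.

\begin{lemma}\label{lem:bilinear}
For every $\eta>0$ there exists $\delta>0$, independent of $J$, such that every linear wave $v$ with $\|v\|_{Y(J)}\leqs1$ and $[v]_J\leqs\delta$ satisfies
\begin{equation*}
\|w\nabla v\|_{L^4(J,L^2)}\leqs\eta\|w\|_{Y(J)},\qquad w\in Y(J).
\end{equation*}
\end{lemma}

\begin{proof}
By Duhamel's formula and Minkowski's inequality we may assume that $w$ is a linear wave of norm one. For $0<\gamma<1$ let $E_N\subseteq J\times\rr3$ be the set where $|P_Nw|>\gamma N^{1/2}$. By \eqref{eq:bernstein},
\begin{equation*}
|w|\leqs w^\gamma+C\sum_NN^{1/2}\mathbf 1_{E_N},
\end{equation*}
and only $O(\gamma^{-2})$ of the sets $E_N$ are nonempty. Using Lemma \ref{lem:refined} we fix $\gamma$ so that $\|w^\gamma\nabla v\|_{L^4(J,L^2)}\leqs\eta/2$.

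We have $|\nabla P_Nw|\lesssim N^{3/2}$ and $|\partial_tP_Nw|\lesssim N^{5/2}$. So each point of $E_N$ is the center of a cylinder of radius $c\gamma N^{-1}$ and duration $c\gamma N^{-2}$ on which $|P_Nw|>\frac\gamma2N^{1/2}$. Over a time interval of length three, the set where this last inequality holds has measure $O(\gamma^{-6}N^{-5})$. Indeed its time projection has measure $O(\gamma^{-4}N^{-2})$ by Proposition \ref{prop:dyadic}, and each section has measure $O(\gamma^{-2}N^{-3})$ because $\|P_Nw\|\lesssim N^{-1}$. Hence $E_N$ is covered by $O(\gamma^{-10})$ sets $J'\times\rB_{1/N}(y)$, where $J'\subseteq J$ is an interval of length at most $N^{-2}$. It remains to prove that
\begin{equation}\label{eq:cell}
N^{1/2}\|\nabla v\|_{L^4(J',L^2(\rB_{1/N}(y)))}\to0\qquad\text{as}\quad\delta\to0,
\end{equation}
uniformly in $N$, $J'$ and $y$.

Let $v_M=P_Mv$. We have $|v_M|\leqs\delta M^{1/2}$ on $J\times\rr3$ and $|\nabla^2v_M|\lesssim M^{5/2}$. Thus $|\nabla v_M|\lesssim\delta^{1/2}M^{3/2}$, and $v_M$ contributes $O(\delta^{1/2}(M/N)^{3/2})$ to \eqref{eq:cell}.

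For $M\geqs N$ we use the momentum identity with $m(x_j)=\arctan(N(x_j-y_j))$, namely
\begin{equation*}
\frac\dd{\dd t}\operatorname{Im}\int m\,\overline{v_M}\,\partial_jv_M\,\dd x=\int\Big(2m'|\partial_jv_M|^2-\big(\tfrac12m'''+m\,\partial_jV\big)|v_M|^2\Big)\dd x.
\end{equation*}
Here $\|v_M\|\lesssim M^{-1}$, $\|\nabla v_M\|\lesssim1$ and
\begin{equation*}
\int|\nabla V||v_M|^2\dd x\lesssim\|\la x\ra^2v_M\|^{3/2}\|v_M\|^{1/2}\lesssim M^{-1/2}.
\end{equation*}
Integration over $J'$ and summation over $j$ give
\begin{equation*}
N^2\int_{J'}\int_{\rB_{1/N}(y)}|\nabla v_M|^2\,\dd x\,\dd t\lesssim\frac NM+\frac{N^2}{M^2}+\frac1{NM^{1/2}}\lesssim\Big(\frac NM\Big)^{1/2}.
\end{equation*}
Since $\|\nabla v_M\|\lesssim1$, the contribution of $v_M$ to \eqref{eq:cell} is also $O((N/M)^{1/8})$. Summing the smaller of the two bounds over $M$ proves \eqref{eq:cell}.
\end{proof}

\begin{proposition}\label{prop:stability}
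For every $B\geqs1$ there exists $\delta>0$ with the following property. Let $u$ and $w$ be solutions on $J$, and let $v$ be a linear wave such that $u=w+v$ at the left endpoint of $J$. If $\|w\|_{Y(J)}+\|v\|_{Y(J)}\leqs B$ and $[v]_J\leqs\delta$, then $\|u\|_{S(J)}\leqs\|w\|_{S(J)}+1$.
\end{proposition}

\begin{proof}
Let $e=F(w+v)-F(w)$. Pointwise we have
\begin{equation*}
|\nabla e|+V^{1/2}|e|\lesssim|w|^4|\nabla v|+(|w|+|v|)^3|v|\big(|\nabla w|+|\nabla v|+V^{1/2}(|w|+|v|)\big).
\end{equation*}
Therefore $\|e\|_{L^1(J,\cH^1)}\lesssim B^3\|w\nabla v\|_{L^4(J,L^2)}+B^4\|v\|_{S(J)}$. Since $|v|\leqs v^\delta$, Lemmas \ref{lem:refined} and \ref{lem:bilinear} show that both terms tend to zero with $\delta$.

Let $r=u-w-v$. On a subinterval $J'$ with left endpoint $t'$, \eqref{eq:difference} gives
\begin{align*}
\|r\|_{Y(J')}\lesssim{}&\|r(t')\|_{\cH^1}+\|e\|_{L^1(J,\cH^1)}\\
&+\big(\|w+v\|_{S(J')}+\|r\|_{Y(J')}\big)^3\big(B+\|r\|_{Y(J')}\big)\|r\|_{Y(J')}.
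\end{align*}
Divide $J$ into intervals $J'$ on which $B\|w+v\|_{S(J')}^3$ is small. Their number can be bounded in terms of $B$. For small $\delta$, a continuity argument on each of them in turn gives $\|r\|_{Y(J)}\leqs C_B\|e\|_{L^1(J,\cH^1)}$, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{thm:NLS}}\label{sec:NLS}

We use the following form of \cite[Theorem~1.1 and Corollary~1.2]{CKSTT}. For every datum in $\dot H^1(\rr3)$ the equation
\begin{equation}\label{eq:euclid}
i\partial_\tau Z+\Delta Z=|Z|^4Z
\end{equation}
has a unique solution in $C([0,\infty),\dot H^1)\cap L^{10}_{\rm loc}([0,\infty),L^{10})$. It conserves energy, and $e^{-i\tau\Delta}Z(\tau)$ converges in $\dot H^1$ to a limit $Z_+$ as $\tau\to\infty$. In particular $Z_+\neq0$ if $Z(0)\neq0$.

Call a number $E\geqs0$ \emph{good} if there exist $t_*\in(0,1]$ and $B>0$ such that $\|u\|_{S(J)}\leqs B$ for every solution with $\cE(u)\leqs E$ on an interval $J$ of length at most $t_*$. Zero is good. By Proposition \ref{prop:local} it suffices to prove that every $E$ is good.

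Suppose that the supremum $E_c$ of the good numbers is finite. Then there are solutions $u_n$ on intervals $I_n$ with
\begin{equation*}
\cE(u_n)\leqs E_c+1/n,\qquad|I_n|\to0,\qquad\|u_n\|_{S(I_n)}\to\infty.
\end{equation*}
We pass to subsequences freely, and constants may depend on $E_c$.

\medskip

\textit{Step 1: a point of concentration.}
After shrinking $I_n$ we can divide it into intervals on each of which the $S$ norm of $u_n$ equals one. Let $J_n$ be the shortest of them. By \eqref{eq:tame} we have $\|u_n\|_{Y(J_n)}\lesssim1$.

By \eqref{eq:bernstein}, the sum of $P_Nu_n$ over $N\leqs c|J_n|^{-1/2}$ has norm at most $\frac12$ in $S(J_n)$ if $c$ is small. By Lemma \ref{lem:refined}, $\|u_n^{\delta_0}\|_{S(J_n)}<\frac12$ for a fixed small $\delta_0>0$. Hence there exist $t_n\in J_n$, $x_n\in\rr3$ and $N_n\geqs c|J_n|^{-1/2}$ such that
\begin{equation}\label{eq:bubble}
|P_{N_n}u_n(t_n,x_n)|\geqs\delta_0N_n^{1/2}.
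\end{equation}
In particular $N_n\to\infty$.

Since the equation is invariant under $u(t)\mapsto\overline{u(-t)}$, we may assume that
\begin{equation}\label{eq:blowup}
\|u_n\|_{S([t_n,\sup I_n])}\to\infty.
\end{equation}
For $K\geqs1$ set $t_n'=t_n+KN_n^{-2}$. As $J_n$ is the shortest interval, $[t_n,t_n']$ meets only $O(K)$ intervals of the partition. In view of \eqref{eq:blowup}, for fixed $K$ and large $n$ we have
\begin{equation}\label{eq:window}
t_n'\in I_n,\qquad\|u_n\|_{S([t_n,t_n'])}^4\lesssim K.
\end{equation}

\medskip

\textit{Step 2: the Euclidean limit.}
Let $\Lambda_nf(x)=N_n^{1/2}f(N_n(x-x_n))$ and $\wt u_n(\tau)=\Lambda_n^{-1}u_n(t_n+\tau N_n^{-2})$. These functions are bounded in $L^\infty_\tau\dot H^1$, and hence in $L^\infty_\tau L^6$. From \eqref{eq:bubble} and \eqref{eq:kernel} we get
\begin{equation}\label{eq:nonzero}
1\lesssim\la N_n^{-1/2}x_n\ra^{-1}\int\la y\ra^{-4}|\wt u_n(0,y)|\,\dd y.
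\end{equation}
The integral is bounded, so $|x_n|\lesssim N_n^{1/2}$. We may therefore assume that the polynomials $V_n(y)=N_n^{-2}V(x_n+y/N_n)$ converge coefficientwise to a constant $\lambda\geqs0$. With $A^{(n)}=-\Delta+V_n$ we have
\begin{equation*}
i\partial_\tau\wt u_n=A^{(n)}\wt u_n+F(\wt u_n),\qquad(\Lambda_nf,\Lambda_ng)_{\cH^1}=(f,A^{(n)}g).
\end{equation*}

Thus $\partial_\tau\wt u_n$ is bounded in $L^\infty_\tau H^{-1}_{\rm loc}$. By the theorems of Rellich and Arzel\`a--Ascoli we may assume that $\wt u_n$ converges in $C([0,K],L^5_{\rm loc})$ for every $K$. Write the limit as $e^{-i\lambda\tau}Z(\tau)$. Then $Z$ solves \eqref{eq:euclid} in the sense of distributions and belongs to $L^\infty([0,\infty),\dot H^1)$. By \eqref{eq:window} it also belongs to $L^4_{\rm loc}([0,\infty),L^\infty)$.

It follows that $F(Z)\in L^1_{\rm loc}\dot H^1$, so $Z$ is continuous with values in $\dot H^1$. Moreover $\|Z\|_{L^{10}}^{10}\leqs\|Z\|_{L^\infty}^4\|Z\|_{L^6}^6$ is locally integrable in time. Finally $Z(0)\neq0$ by \eqref{eq:nonzero}. Hence $Z$ has a scattering state $Z_+\neq0$.

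\medskip

\textit{Step 3: subtraction of a linear wave lowers the energy.}
Let $Q(f,g)=\int(|\xi|^2+\lambda)\widehat f\,\overline{\widehat g}\,\dd\xi$. Since $Z_+\neq0$, we can choose $g$ with $\widehat g\in C_c^\infty(\rr3\setminus0)$ such that $\operatorname{Re}Q(Z_+,g)>0$. After multiplying $g$ by a small positive number we have
\begin{equation*}
2c_0:=2\operatorname{Re}Q(Z_+,g)-Q(g,g)>0.
\end{equation*}
Define $v_n(t)=e^{-i(t-t_n)A}\Lambda_ng$ and $g_\tau=e^{-i\lambda\tau}e^{i\tau\Delta}g$. Then $\|v_n\|_{\cH^1}^2\to Q(g,g)$. For fixed $K$ the functions $g_\tau$, $0\leqs\tau\leqs K$, are bounded in $\cS$. So Duhamel's formula gives
\begin{equation*}
\|v_n(t_n')-\Lambda_ng_K\|_{\cH^1}\leqs\int_0^K\big\|(A^{(n)})^{1/2}(V_n-\lambda)g_\tau\big\|\,\dd\tau\to0.
\end{equation*}
We have $\wt u_n(K)\to e^{-i\lambda K}Z(K)$ weakly in $L^6$ and $A^{(n)}g_K\to(-\Delta+\lambda)g_K$ in $\cS$. Consequently
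\begin{equation*}
(u_n(t_n'),v_n(t_n'))_{\cH^1}\to Q(e^{-iK\Delta}Z(K),g),\qquad\|v_n(t_n')\|_{L^6}\to\|e^{iK\Delta}g\|_{L^6}.
\end{equation*}
As $K\to\infty$ these limits tend to $Q(Z_+,g)$ and to zero respectively. Expanding the energy, we conclude that for all large $K$, and for $n$ large depending on $K$,
\begin{equation}\label{eq:decrement}
\cE\big(u_n(t_n')-v_n(t_n')\big)\leqs E_c-c_0.
\end{equation}

\medskip

\textit{Step 4: conclusion.}
Let $I_n'=[t_n',\sup I_n]$, and let $w_n$ be the solution with $w_n(t_n')=u_n(t_n')-v_n(t_n')$. The number $E_c-c_0$ is nonnegative by \eqref{eq:decrement}, and hence good. Since $|I_n'|\to0$, Proposition \ref{prop:local} and \eqref{eq:tame} show that $w_n$ exists on $I_n'$ for large $n$, and
\begin{equation*}
\|w_n\|_{Y(I_n')}+\|v_n\|_{Y(I_n')}\leqs B
\end{equation*}
with $B\geqs1$ independent of $K$ and $n$. Let $\delta$ be the number given by Proposition \ref{prop:stability} for this $B$.

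We have $\|v_n\|\lesssim N_n^{-1}$ and $\|Av_n\|\lesssim N_n$. By \eqref{eq:bernstein},
\begin{equation*}
M^{-1/2}\|P_Mv_n(t)\|_{L^\infty}\lesssim\min(M/N_n,\,N_n/M).
\end{equation*}
The left hand side is thus at most $\delta$ unless $C_\delta^{-1}\leqs M/N_n\leqs C_\delta$. For these remaining $M$ we use $\|\Lambda_ng\|_{L^1}\lesssim N_n^{-5/2}$ and Proposition \ref{prop:extinction}. For any $\gamma>0$ they give
\begin{equation*}
M^{-1/2}\|P_Mv_n(t)\|_{L^\infty}\lesssim\gamma\,C_\delta^{5/2},\qquad t\in I_n',
\end{equation*}
once $K$ and $n$ are large enough.

We can therefore fix $K$ so that \eqref{eq:decrement} and $[v_n]_{I_n'}\leqs\delta$ hold for all large $n$. Proposition \ref{prop:stability} then shows that $\|u_n\|_{S(I_n')}$ is bounded. Together with \eqref{eq:window} this contradicts \eqref{eq:blowup}. Hence every $E$ is good.
\qed

\begin{thebibliography}{99}

\bibitem{BL} J.~Bergh and J.~L\"ofstr\"om, \emph{Interpolation Spaces. An Introduction}, Springer, Berlin, 1976.

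\bibitem{Bourgain1} J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. \textbf{3} (1993), 107--156.

\bibitem{Bourgain2} J.~Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. \textbf{12} (1999), 145--171.

\bibitem{BR} A.~Bouzouina and D.~Robert, \emph{Uniform semiclassical estimates for the propagation of quantum observables}, Duke Math. J. \textbf{111} (2002), 223--252.

\bibitem{BGT} N.~Burq, P.~G\'erard and N.~Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. \textbf{126} (2004), 569--605.

\bibitem{CRW1} M.~Cappiello, L.~Rodino and P.~Wahlberg, \emph{Propagation of anisotropic Gabor singularities for Schr\"odinger type equations}, J. Evol. Equ. \textbf{24} (2024).

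\bibitem{CRW2} M.~Cappiello, L.~Rodino and P.~Wahlberg, \emph{Propagation of singularities for anharmonic Schr\"odinger equations}, arXiv preprint, June 2024.

\bibitem{Carles} R.~Carles, \emph{Sharp weights in the Cauchy problem for nonlinear Schr\"odinger equations with potential}, arXiv:1409.5759.

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\mathbf R^3$}, Ann. of Math. \textbf{167} (2008), 767--865.

\bibitem{CR} M.~Combescure and D.~Robert, \emph{Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow}, Asymptot. Anal. \textbf{14} (1997), 377--404.

\bibitem{DS} M.~Dimassi and J.~Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical Limit}, Cambridge University Press, 1999.

\bibitem{Fujiwara} D.~Fujiwara, \emph{Remarks on convergence of the Feynman path integrals}, Duke Math. J. \textbf{47} (1980), 559--600.

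\bibitem{Huxley} M.~N.~Huxley, \emph{On the difference between consecutive primes}, Invent. Math. \textbf{15} (1972), 164--170.

\bibitem{IP} A.~D.~Ionescu and B.~Pausader, \emph{The energy-critical defocusing NLS on $\mathbf T^3$}, Duke Math. J. \textbf{161} (2012), 1581--1612.

\bibitem{Jao1} C.~Jao, \emph{The energy-critical quantum harmonic oscillator}, Comm. Partial Differential Equations \textbf{41} (2016), 79--133.

\bibitem{Jao2} C.~Jao, \emph{Energy-critical NLS with potentials of quadratic growth}, Discrete Contin. Dyn. Syst. \textbf{38} (2018), 563--587.

\bibitem{KVZ} R.~Killip, M.~Visan and X.~Zhang, \emph{Energy-critical NLS with quadratic potentials}, Comm. Partial Differential Equations \textbf{34} (2009), 1531--1565.

\bibitem{MMT} J.~Marzuola, J.~Metcalfe and D.~Tataru, \emph{Wave packet parametrices for evolutions governed by PDO's with rough symbols}, Proc. Amer. Math. Soc. \textbf{136} (2008), 597--604.

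\bibitem{Mizutani} H.~Mizutani, \emph{Strichartz estimates for Schr\"odinger equations with variable coefficients and unbounded potentials II. Superquadratic potentials}, Commun. Pure Appl. Anal. \textbf{13} (2014), 2177--2210.

\bibitem{Montgomery} H.~L.~Montgomery, \emph{Topics in Multiplicative Number Theory}, Lecture Notes in Math. \textbf{227}, Springer, Berlin, 1971.

\bibitem{PTW} B.~Pausader, N.~Tzvetkov and X.~Wang, \emph{Global regularity for the energy-critical NLS on $\mathbf S^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{31} (2014), 315--338.

\bibitem{RW} L.~Rodino and P.~Wahlberg, \emph{The filter of singularities in global anisotropic microlocal analysis}, arXiv:2604.19619.

\bibitem{SVT} R.~Schubert, R.~O.~Vallejos and F.~Toscano, \emph{How do wave packets spread? Time evolution on Ehrenfest time scales}, arXiv:1112.4056.

\bibitem{Tataru} D.~Tataru, \emph{Phase space transforms and microlocal analysis}, in Phase Space Analysis of Partial Differential Equations, Vol.~II, Scuola Norm. Sup., Pisa, 2004, 505--524.

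\bibitem{Yajima} K.~Yajima, \emph{Smoothness and non-smoothness of the fundamental solution of time dependent Schr\"odinger equations}, Comm. Math. Phys. \textbf{181} (1996), 605--629.

\bibitem{YZ} K.~Yajima and G.~Zhang, \emph{Local smoothing property and Strichartz inequality for Schr\"odinger equations with potentials superquadratic at infinity}, J. Differential Equations \textbf{202} (2004), 81--110.

\bibitem{Yomdin} Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

\end{thebibliography}

\end{document}
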